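\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\newcommand{\Hm}{\mathcal{H}^{n-1}}
\newcommand{\Ph}{\mathcal{P}}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
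\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Least-area hulls and Robin eigenvalues]{Least-area hulls and Robin eigenvalues with negative boundary parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\Omega\subset\R^n$ be a bounded Lipschitz open set. We show that its first Robin eigenvalue with negative boundary parameter is at most that of the ball with the same surface area, and that only the ball gives equality. Nothing is assumed about the shape or the topology of $\Omega$. This extends the planar theorem of Antunes, Freitas and Krej\v{c}i\v{r}\'{\i}k to all dimensions, where it was known under convexity assumptions. The estimate holds for the $p$-Laplacian, has a remainder linear in the isoperimetric deficit, and stays true if the area of $\partial\Omega$ is replaced by the area of the least-area hull of $\Omega$.

Under a volume constraint, we prove Bareket's inequality in every dimension, for an explicit range of the parameter which does not depend on the shape of $\Omega$. Both results rest on a Brunn--Minkowski inequality for the areas of hulls. We derive it from a viscosity inequality for Minkowski sums of level sets of capacitary potentials.
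\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Background}
Among domains of a given size with an attractive boundary, which one has the highest ground state energy? Let $n\ge2$, $1<p<\infty$ and $\alpha>0$. For a nonempty bounded open set $\Omega\subset\R^n$ with Lipschitz boundary put
\begin{equation}\label{eq:lambda}
\lambda(\Omega)=\inf_{u\in W^{1,p}(\Omega)\setminus\{0\}}\frac{\int_\Omega|\nabla u|^p\,dx-\alpha\int_{\partial\Omega}|u|^p\,d\Hm}{\int_\Omega|u|^p\,dx}.
\end{equation}
For $p=2$ this is the lowest eigenvalue of $-\Delta$ with the boundary condition $\partial_\nu u=\alpha u$. The Robin parameter in the usual convention is $-\alpha<0$.

Bareket \cite{Bareket77} conjectured that the ball maximizes $\lambda$ among domains of given \emph{volume}. Ferone, Nitsch and Trombetti \cite{FNT15} confirmed this for domains close to a ball. Freitas and Krej\v{c}i\v{r}\'{\i}k \cite{FK15} then showed that spherical shells beat the ball when $\alpha$ is large. They also showed that in the plane the conjecture is true for all $\alpha$ below a threshold depending only on the area.

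With the \emph{perimeter} as the measure of size, the picture is simpler. Antunes, Freitas and Krej\v{c}i\v{r}\'{\i}k \cite{AFK17} proved that the disc is the maximizer among all smooth planar domains, for every $\alpha$, and raised the problem in higher dimensions. Bucur, Ferone, Nitsch and Trombetti \cite{BFNT19} solved it for convex sets in $\R^n$, and Vikulova \cite{Vikulova22} treated convex and axiconvex domains in $\R^3$.

The two planar theorems need no assumption on the shape of the domain. To our knowledge, it has remained open whether either of them holds in this generality for $n\ge3$:
\begin{itemize}
\item Does the ball maximize $\lambda$ among all domains of given surface area, for every $\alpha$?
\item Does the ball maximize $\lambda$ among all domains of given volume, for $\alpha$ below a threshold depending only on the dimension and the volume?
\end{itemize}
We answer both questions in the affirmative.

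\subsection{Hulls of parallel sets}
Write $P$ for the perimeter, $B_r$ for the open ball of radius $r$ about the origin, and $\omega=P(B_1)$. The results of \cite{FK15,AFK17,BFNT19} use test functions which depend only on the distance to the boundary, a device going back to Payne and Weinberger \cite{PW61}. What makes it work is the bound
\begin{equation}\label{eq:parallel}
P\big(\{x\in\Omega:\dist(x,\partial\Omega)>t\}\big)\le\omega\,(R-t)_+^{n-1},\qquad P(\Omega)=\omega R^{n-1}.
\end{equation}
It holds for convex sets, but not in general. If a thin tunnel is drilled through a ball in $\R^3$, the area of the boundary hardly changes, while the parallel sets acquire a tube of radius about $t$.

We get around this with an idea from Tkachev's recent work on $p$-minimal tubes \cite{Tkachev26}. He replaces the sections of a hypersurface, whose topology is unknown, by their convex hulls. The points at which the hulls are tested turn out to be regular points of the height. A viscosity argument at these points leads to a closed inequality for the size of the hulls, in which the rotationally symmetric solution is extremal.

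Convex hulls cannot serve here, because for $n\ge3$ they may have more area than the set itself. We use the hull which minimizes area. For a bounded measurable set $E$ let
\begin{equation}\label{eq:hull}
\Ph(E)=\inf\{P(F):\ F\text{ bounded},\ E\subset F\text{ a.e.}\}=\omega\,R_*(E)^{n-1}.
\end{equation}
The second equality defines the \emph{hull radius} $R_*(E)$. The largest minimizer $E^*$ is the \emph{least-area hull} of $E$, also called the strictly outward minimizing hull \cite{BT84,HI01,FM22}. For a connected open set in the plane it is the convex hull. Two facts drive the proofs.
\begin{itemize}
\item \emph{A Minkowski sum of level sets is tested only at regular points} (Lemma~\ref{lem:regular}). Critical points of the potentials therefore play no role, and \eqref{eq:parallel} follows for the hull of an arbitrary open set.
\item \emph{The filled-in region pays for the hidden boundary} (Proposition~\ref{prop:transplant}). Part of $\partial\Omega$ lies deep inside $\Omega^*$, where the test function is small. This loss is less than the energy which the test function would spend in $\Omega^*\setminus\Omega$.
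\end{itemize}

\subsection{Main results}
For $1\le q<n$ and a compact set $K\subset\R^n$, the $q$-capacity is
\begin{equation}\label{eq:cap}
\Cp_q(K)=\inf\Big\{\int_{\R^n}|\nabla\varphi|^q\,dx:\ \varphi\text{ Lipschitz with compact support},\ \varphi\ge1\text{ on }K\Big\}.
\end{equation}
The exponent $q$ is auxiliary and is unrelated to $p$.

\begin{theoremA}[Theorem~\ref{thm:BM}]
Let $1\le q<n$. For all nonempty compact sets $K_0,K_1\subset\R^n$,
\begin{equation}\label{eq:BM}
\Cp_q(K_0+K_1)^{\frac1{n-q}}\ \ge\ \Cp_q(K_0)^{\frac1{n-q}}+\Cp_q(K_1)^{\frac1{n-q}}.
\end{equation}
\end{theoremA}

The case $q=1$ is a statement about hulls.

\begin{theoremB}[Theorems~\ref{thm:BMhull} and~\ref{thm:parallel}]
For all nonempty bounded open sets $V_0,V_1\subset\R^n$,
\[
R_*(V_0+V_1)\ge R_*(V_0)+R_*(V_1).
\]
Moreover, if $\Omega$ is a nonempty bounded open set and $U$ is the largest open set contained a.e.\ in $\Omega^*$, then
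\[
P\big(\{x\in U:\dist(x,\partial U)>t\}\big)\le\omega\,\big(R_*(\Omega)-t\big)_+^{n-1}\qquad\text{for all }t>0.
\]
\end{theoremB}

The next theorem answers the first question.

\begin{theoremC}[Theorem~\ref{thm:perimeter}]
Let $n\ge2$, $1<p<\infty$ and $\alpha>0$. Let $\Omega\subset\R^n$ be a bounded Lipschitz open set, and let $B$ be a ball with $P(B)=P(\Omega)$. Then
\begin{equation}\label{eq:mainC}
\lambda(\Omega)\ \le\ \lambda(B)-c\,\big(|B|-|\Omega|\big),
\end{equation}
where $c>0$ depends only on $n,p,\alpha$ and the radius of $B$. In particular $\lambda(\Omega)\le\lambda(B)$, with equality only if $\Omega$ is a translate of $B$. The last assertion holds for every ball $B$ with $P(B)\ge\Ph(\Omega)$.
\end{theoremC}

Since $\Ph(\Omega)\le\min\{P(\Omega),P(\conv\Omega)\}$, the comparison ball may be much smaller than the ball of equal perimeter. The same method answers the second question.

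\begin{theoremD}[Theorem~\ref{thm:volume}]
Let $n\ge2$ and $1<p<\infty$, and suppose that
\begin{equation}\label{eq:range}
\alpha^{\frac1{p-1}}\,r\ \le\ \frac{\log n}{2p}.
\end{equation}
Then $\lambda(\Omega)\le\lambda(B_r)$ for every bounded Lipschitz open set $\Omega\subset\R^n$ with $|\Omega|=|B_r|$, with equality only if $\Omega$ is a ball.
\end{theoremD}

For the Laplacian, \eqref{eq:range} reads $\alpha r\le\frac14\log n$. Some restriction is necessary by \cite{FK15}. We do not claim that this one is optimal.

\subsection{Relation to previous work}
\emph{Robin eigenvalues.} For convex sets and $p=2$, the inequality in Theorem~C is the theorem of \cite{BFNT19}. Quantitative forms for convex sets were found by Cito and La Manna \cite{CLM21} and, for the $p$-Laplacian, by Amato, Gentile and Masiello \cite{AGM22}. As in these papers, we transplant the eigenfunction of the ball along a distance function. The new steps are to measure the distance from the boundary of the hull, and to compare $\partial\Omega$ with the hull level by level. Theorem~D extends the planar result of \cite{FK15} to all dimensions and all $p$. We do not address the volume-constrained problem for large $\alpha$ within the class of convex or simply connected domains.

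\emph{Capacities.} For convex bodies, Theorem~A is due to Borell \cite{Borell83} for $q=2$ and to Colesanti and Salani \cite{CS03} for $1<q<n$; for $q=1$ it is the classical Brunn--Minkowski inequality for surface area. Adding the level sets of two potentials is an idea of Gabriel \cite{Gabriel57}, Lewis \cite{Lewis77} and Borell, and our second-order computation is a variant of those in \cite{CS03,LS07}. We add only the observation that convexity can be dropped once the contact points are known to be regular. This step, and the layout of Sections~\ref{sec:contact} and~\ref{sec:main}, follow \cite{Tkachev26}. We do not know a reference for \eqref{eq:BM} for general compact sets.

\emph{Hulls and mean curvature.} For smooth outward minimizing sets, the infinitesimal form of Theorem~B with $V_1$ a ball is the Minkowski inequality of Huisken, Freire--Schwartz \cite{FS14} and Agostiniani--Fogagnolo--Mazzieri \cite{AFM22}; see Remark~\ref{rem:Minkowski}. The passage to the limit $q\to1$ is taken from \cite{AFM22}. In $\R^3$, Topping \cite{Topping26} recently used the mean-convex hull to prove his diameter conjecture for embedded surfaces, and the Minkowski inequality is now known for all mean-convex surfaces; see \cite{LiLi26}. These results are not used below. Lower bounds for $\int|H|$ do not control the inner parallel sets of a domain whose mean curvature changes sign.

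\subsection*{Organization}
Section~\ref{sec:prelim} recalls what we need about hulls and capacities. Contact points are studied in Section~\ref{sec:contact}, and Theorem~A is proved in Section~\ref{sec:main}. Section~\ref{sec:parallel} contains Theorem~B. Theorems~C and~D are proved in Sections~\ref{sec:robin} and~\ref{sec:volume}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Perimeter and hulls}
The following facts can be found in \cite{AFP00,Maggi12}.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} $P(E\cup F)+P(E\cap F)\le P(E)+P(F)$. The perimeter is lower semicontinuous in $L^1$, and subsets of a fixed ball with uniformly bounded perimeter form a precompact family in $L^1$.
\item\label{P2} If $|E|=|B_r|$, then $P(E)\ge\omega r^{n-1}$, with equality only if $E$ is a ball up to a null set.
\item\label{P3} $P(E)\le\Hm(\partial E)$ for every open set $E$, with equality if $E$ is bounded and Lipschitz.
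\item\label{P4} If $d\ge0$ is Lipschitz with compact support, then $P(\{d>t\})=\Hm(\{d=t\})$ for a.e.\ $t>0$, and for Borel functions $g\ge0$
\[
\int_{\R^n}g\,|\nabla d|\,dx=\int_0^\infty\int_{\{d=t\}}g\,d\Hm\,dt .
\]
\end{enumerate}

The next lemma is well known \cite{BT84,FM22}. We include the proof, since no regularity theory is needed for it.

\begin{lemma}\label{lem:hull}
Let $E,F$ be bounded measurable sets. The infimum in \eqref{eq:hull} is attained, and one minimizer $E^*$ contains all the others up to null sets. Moreover:
\begin{enumerate}[label=(\roman*)]
\item if $E\subset F$ a.e., then $\Ph(E)\le\Ph(F)$ and $E^*\subset F^*$ a.e.;
\item $(E+y)^*=E^*+y$ and $(E^*)^*=E^*$, up to null sets;
\item if $E$ is the increasing union of measurable sets $E_j$, then $\Ph(E_j)\to\Ph(E)$;
\item $|E|\le|B_{R_*(E)}|$. If $|E|>0$, equality holds if and only if $E$ is a ball up to a null set.
\end{enumerate}
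\end{lemma}

\begin{proof}
Let $B\supset E$ be a ball and let $G$ be a competitor of finite perimeter with $|G\setminus B|>0$. Then $P(G\cup B)>P(B)$ by \ref{P2}, so $P(G\cap B)<P(G)$ by \ref{P1}. Hence minimizers exist and all of them lie in $B$. By \ref{P1}, there is a minimizer $E^*$ of largest volume, and the union of two minimizers is a minimizer. So $E^*$ contains every minimizer.

(i) The first claim is clear. The set $E^*\cap F^*$ is a competitor for $E$, so \ref{P1} gives $P(E^*\cup F^*)\le P(F^*)$. Thus $E^*\cup F^*$ is a minimizer for $F$ and lies in $F^*$.

(ii) Translation invariance is clear. Since $\Ph(E^*)\le P(E^*)=\Ph(E)$, the set $(E^*)^*$ is a minimizer for $E$ and lies in $E^*$.

(iii) By (i) the sets $E_j^*$ increase and lie in $E^*$. Their union is a competitor for $E$ with perimeter at most $\lim\Ph(E_j)\le\Ph(E)$.

(iv) By \ref{P2}, $|E|\le|E^*|\le|B_{R_*(E)}|$, and equality forces $E=E^*$ to be a ball. For a ball of radius $r$ we also have $R_*\le r$, because it competes for itself.
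\end{proof}

\subsection{Capacities and potentials}
We call a compact set \emph{smooth} if it is the closure of a nonempty bounded open set with smooth boundary, and \emph{full} if its complement is connected. The \emph{filling} $\widehat K$ of a compact set $K$ is the complement of the unbounded component of $\R^n\setminus K$. Filling is monotone and idempotent, commutes with translations, and takes smooth sets to smooth full sets. Put
\[
\rho_q(K)=\big(\Cp_q(K)/\Cp_q(\overline{B_1})\big)^{1/(n-q)}.
\]
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} The capacity is monotone. For every $\varepsilon>0$, a compact set $K$ has a neighbourhood whose compact subsets have capacity at most $\Cp_q(K)+\varepsilon$. Also $\Cp_q(\widehat K)=\Cp_q(K)$. For the second claim, multiply an admissible function by a constant slightly larger than $1$. For the third, truncate it at $1$ and set it equal to $1$ on $\widehat K$.
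\item\label{C2} Let $1<q<n$ and let $K$ be smooth and full. Its \emph{potential} $u\in C(\R^n)$ equals $1$ on $K$, and satisfies $0<u<1$ and $\Delta_qu=\operatorname{div}(|\nabla u|^{q-2}\nabla u)=0$ in $\R^n\setminus K$. It is of class $C^1$ in $\R^n\setminus K$, smooth near points where $\nabla u\neq0$, and
\[
u(x)=\big(1+o(1)\big)\Big(\frac{\rho_q(K)}{|x|}\Big)^{\frac{n-q}{q-1}}\qquad\text{as }|x|\to\infty;
\]
see \cite{KV86}, \cite[\S2]{AFM22}.
\item\label{C3} \emph{Hopf's lemma} \cite{Tolksdorf83,Vazquez84}. Let $u$ be $q$-harmonic near the closure of an open ball $D$. If $y\in\partial D$ and $u<u(y)$ in $D$, then the outer normal derivative of $u$ at $y$ is positive.
\item\label{C4} \emph{Viscosity comparison} \cite{JLM01}. Let $1<q<\infty$, let $G$ be a bounded domain, and let $v,w\in C(\overline G)$ with $w$ $q$-harmonic in $G$. Suppose that $\Delta_q\varphi(x)\ge0$ whenever a $C^2$ function $\varphi$ touches $v$ from above at a point $x\in G$ with $\nabla\varphi(x)\ne0$. If $v\le w$ on $\partial G$, then $v\le w$ in $G$.
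\end{enumerate}

\section{Summands are regular points}\label{sec:contact}

In this section $1<q<n$, and $K_0,K_1$ are smooth full compact sets with potentials $u_0,u_1$. The sets $\{u_i\ge t\}$ may have any topology, and the $u_i$ may have critical points. Define
\begin{equation}\label{eq:v}
v(x)=\max_{y_0+y_1=x}\ \min\{u_0(y_0),u_1(y_1)\},
\end{equation}
so that $\{v\ge t\}=\{u_0\ge t\}+\{u_1\ge t\}$ for $0<t\le1$. The maximum is attained, because the $u_i$ are positive, continuous and tend to $0$ at infinity. Since they are uniformly continuous, so is $v$. Moreover $0<v\le1$, $v\to0$ at infinity, and $v<1$ outside $K_0+K_1$.

\begin{definition}
A \emph{contact pair} for $x\in\R^n$ is a pair $(x_0,x_1)$ which attains the maximum in \eqref{eq:v}.
\end{definition}

If $\varphi$ touches $v$ from above at $x$ and $(x_0,x_1)$ is a contact pair for $x$, then
\begin{equation}\label{eq:basic}
\min\{u_0(x_0+\xi_0),\,u_1(x_1+\xi_1)\}\ \le\ \varphi(x+\xi_0+\xi_1)
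\end{equation}
for all small $\xi_0,\xi_1$, with equality at $\xi_0=\xi_1=0$.

\begin{lemma}\label{lem:regular}
Let $x\notin K_0+K_1$, and let $\varphi\in C^2$ touch $v$ from above at $x$ with $\nabla\varphi(x)\ne0$. Put $t=v(x)$ and $\theta=\nabla\varphi(x)/|\nabla\varphi(x)|$. Then every contact pair for $x$ satisfies
\[
u_i(x_i)=t,\qquad\nabla u_i(x_i)=\mu_i\theta\quad\text{with }\mu_i>0,\qquad i=0,1.
\]
In particular $u_i$ is smooth near $x_i$.
\end{lemma}

\begin{proof}
Both values $u_i(x_i)$ are at least $t$. Suppose that $u_1(x_1)>t$. Then \eqref{eq:basic} with $\xi_0=0$ gives $\varphi\ge t=\varphi(x)$ near $x$, which contradicts $\nabla\varphi(x)\ne0$. Thus $u_1(x_1)=t$, and likewise $u_0(x_0)=t$. As $t<1$, we have $x_i\notin K_i$.

The set $\{\varphi<t\}$ contains an arbitrarily small open ball $D$ with $x\in\partial D$ and outer normal $\theta$ at $x$. Take $\xi_1=0$ in \eqref{eq:basic}. Since $u_1(x_1)=t$, we find that $u_0<t$ in the ball $D+x_0-x$, whose boundary passes through $x_0$. Hence the tangential derivatives of $u_0$ vanish at $x_0$, and its derivative in the direction $\theta$ is positive by \ref{C3}. The same argument applies to $u_1$.
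\end{proof}

\section{The inequality for capacities}\label{sec:main}

\begin{theorem}\label{thm:visc}
Under the assumptions of Lemma~\ref{lem:regular}, $\Delta_q\varphi(x)\ge0$.
\end{theorem}

\begin{proof}
We distribute a displacement of $x$ between $x_0$ and $x_1$ in such a way that the two potentials agree to second order.

\emph{Step 1: first order.} Let $\mu_0,\mu_1$ be as in Lemma~\ref{lem:regular}, and put
\[
s_0=\frac{\mu_1}{\mu_0+\mu_1},\qquad s_1=\frac{\mu_0}{\mu_0+\mu_1},\qquad\mu=s_0\mu_0=s_1\mu_1.
\]
For $\xi\in\R^n$, $\zeta\in\R$ and small $\varepsilon$ of either sign, let
\[
\xi_0=\varepsilon s_0\xi+\varepsilon^2\zeta\theta,\qquad\xi_1=\varepsilon s_1\xi-\varepsilon^2\zeta\theta,
\]
so that $\xi_0+\xi_1=\varepsilon\xi$. With $A_i=\frac12s_i^2D^2u_i(x_i)[\xi,\xi]$, Taylor's formula gives
\begin{align*}
u_0(x_0+\xi_0)&=t+\varepsilon\mu\scal{\theta}{\xi}+\varepsilon^2(A_0+\mu_0\zeta)+o(\varepsilon^2),\\
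u_1(x_1+\xi_1)&=t+\varepsilon\mu\scal{\theta}{\xi}+\varepsilon^2(A_1-\mu_1\zeta)+o(\varepsilon^2).
\end{align*}

\emph{Step 2: second order.} Choose $\zeta$ with $A_0+\mu_0\zeta=A_1-\mu_1\zeta$. Since $s_0+s_1=1$ and $s_0\mu_0=s_1\mu_1$, the common value is $s_0A_0+s_1A_1$. By \eqref{eq:basic},
\[
\varphi(x+\varepsilon\xi)\ge t+\varepsilon\mu\scal{\theta}{\xi}+\varepsilon^2(s_0A_0+s_1A_1)+o(\varepsilon^2).
\]
This holds for both signs of $\varepsilon$ and for every $\xi$. Therefore $\nabla\varphi(x)=\mu\theta$ and
\begin{equation}\label{eq:Hess}
D^2\varphi(x)\ \ge\ s_0^3\,D^2u_0(x_0)+s_1^3\,D^2u_1(x_1).
\end{equation}

\emph{Step 3: the equation.} The matrix $G=\mathrm{Id}+(q-2)\,\theta\otimes\theta$ is positive definite. At a point where $\nabla u$ is a positive multiple of $\theta$, we have $\Delta_qu=|\nabla u|^{q-2}\tr(G\,D^2u)$. So $\tr(G\,D^2u_i(x_i))=0$ for $i=0,1$, and \eqref{eq:Hess} yields $\tr(G\,D^2\varphi(x))\ge0$.
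\end{proof}

To reach $q=1$ we use the following known limit, with the proof from \cite{AFM22}.

\begin{lemma}\label{lem:limit}
For every compact set $K$, $\Cp_q(K)\to\Cp_1(K)$ as $q\downarrow1$.
\end{lemma}

\begin{proof}
Testing with a fixed function gives $\limsup\Cp_q(K)\le\Cp_1(K)$. Conversely, let $\varphi\ge0$ be admissible, and put $k=q(n-1)/(n-q)$ and $q^*=nq/(n-q)$. The function $\varphi^k$ is admissible too, and $(k-1)q/(q-1)=q^*$. H\"older's inequality and the Sobolev inequality $\|\varphi\|_{q^*}\le k\|\nabla\varphi\|_q$ give
\[
\Cp_1(K)\le k\int\varphi^{k-1}|\nabla\varphi|\,dx\le k\,\|\varphi\|_{q^*}^{k-1}\|\nabla\varphi\|_q\le k^k\|\nabla\varphi\|_q^k.
\]
Hence $\Cp_1(K)\le k^k\Cp_q(K)^{k/q}$, and $k\to1$ as $q\to1$.
\end{proof}

\begin{theorem}\label{thm:BM}
Inequality \eqref{eq:BM} holds for $1\le q<n$ and all nonempty compact sets $K_0,K_1$.
\end{theorem}

\begin{proof}
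By Lemma~\ref{lem:limit} we may assume that $q>1$. We must show that $\rho_q(K_0+K_1)\ge\rho_q(K_0)+\rho_q(K_1)$.

\emph{Step 1: smooth full sets.} Let $K_0,K_1,K$ be smooth and full, with $K_0+K_1\subset K$. Let $w$ be the potential of $K$, and let $v$ be given by \eqref{eq:v}. For $\varepsilon>0$ and large $T$ we have $v\le w+\varepsilon$ on the boundary of $B_T\setminus K$. By Theorem~\ref{thm:visc} and \ref{C4}, this inequality holds in $B_T\setminus K$. Hence $v\le w$ in $\R^n$.

Write $\rho_i=\rho_q(K_i)$ and fix a unit vector $e$. By \ref{C2}, as $T\to\infty$,
\[
w\big(T(\rho_0+\rho_1)e\big)\ \ge\ \min\{u_0(T\rho_0e),u_1(T\rho_1e)\}=\big(1+o(1)\big)\,T^{-\frac{n-q}{q-1}}.
\]
Applying \ref{C2} to $w$, we obtain $\rho_q(K)\ge\rho_0+\rho_1$.

\emph{Step 2: general sets.} Let $\varepsilon>0$. By \ref{C1} there is a smooth compact set $L$ which contains $K_0+K_1$ in its interior and has $\rho_q(L)\le\rho_q(K_0+K_1)+\varepsilon$. Choose smooth compact sets $L_i\supset K_i$ with $L_0+L_1\subset L$.

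For $y\in L_1$, the set $\widehat{L_0}+y$ is the filling of $L_0+y$, so it lies in $\widehat L$. Thus $\widehat{L_0}+L_1\subset\widehat L$. Repeating the argument in the second summand gives $\widehat{L_0}+\widehat{L_1}\subset\widehat L$. By Step~1 and \ref{C1},
\[
\rho_q(K_0)+\rho_q(K_1)\le\rho_q(\widehat{L_0})+\rho_q(\widehat{L_1})\le\rho_q(\widehat L)\le\rho_q(K_0+K_1)+\varepsilon.\qedhere
\]
\end{proof}

\section{Parallel sets of the hull}\label{sec:parallel}

\begin{theorem}\label{thm:BMhull}
If $V_0,V_1$ are nonempty bounded open sets, then
\[
R_*(V_0+V_1)\ge R_*(V_0)+R_*(V_1).
\]
\end{theorem}

\begin{proof}
If a compact set $K$ lies in a bounded open set $V$, then
\begin{equation}\label{eq:capP}
\Ph(K)\le\Cp_1(K)\le\Ph(V).
\end{equation}
Indeed, if $\varphi\ge0$ is admissible for $K$, then $\{\varphi>t\}\supset K$ for $0<t<1$, and the first inequality follows from \ref{P4}. For the second, mollify the characteristic function of $V^*$ at a small scale. The result equals $1$ on $K$, and the integral of the length of its gradient is at most $P(V^*)$.

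Now let $K_i\subset V_i$ be nonempty and compact. By \eqref{eq:capP} and Theorem~\ref{thm:BM} with $q=1$,
\[
\Ph(K_0)^{\frac1{n-1}}+\Ph(K_1)^{\frac1{n-1}}\le\Cp_1(K_0+K_1)^{\frac1{n-1}}\le\Ph(V_0+V_1)^{\frac1{n-1}}.
\]
Let $K_i$ increase to $V_i$ and apply Lemma~\ref{lem:hull}(iii).
\end{proof}

\begin{remark}\label{rem:Minkowski}
Let $\Omega$ be smooth with $\Ph(\Omega)=P(\Omega)$. Theorem~\ref{thm:BMhull} gives $P(\Omega+B_t)\ge\omega(R_*(\Omega)+t)^{n-1}$, with equality at $t=0$. Differentiating there recovers the inequality
\[
\int_{\partial\Omega}H\,d\Hm\ge(n-1)\,\omega^{\frac1{n-1}}P(\Omega)^{\frac{n-2}{n-1}}
\]
of \cite{FS14,AFM22}, where $H$ is the sum of the principal curvatures.
\end{remark}

For the rest of this section $\Omega$ is a nonempty bounded open set and $R_*=R_*(\Omega)$. Let $U$ be the union of all open balls $D$ with $|D\setminus\Omega^*|=0$. Then $U$ is open and bounded, $\Omega\subset U$, and $U\subset\Omega^*$ a.e. Put
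\begin{equation}\label{eq:d}
d(x)=\dist(x,\R^n\setminus U),\qquad U_t=\{d>t\}.
\end{equation}
We have $|\nabla d|=1$ a.e.\ in $U$. In particular $\{d=t\}$ is a null set for every $t>0$.

\begin{lemma}\label{lem:ownhull}
For every $t>0$, $U_t^*=U_t$ up to a null set. Hence $P(U_t)=\Ph(U_t)$.
\end{lemma}

\begin{proof}
If $|y|<t$, then $U_t+y\subset U\subset\Omega^*$ a.e. By Lemma~\ref{lem:hull}(i) and (ii), $U_t^*+y\subset\Omega^*$ a.e. Fubini's theorem now shows that, for a.e.\ $x\in U_t^*$, almost all of the ball $x+B_t$ lies in $\Omega^*$. For such $x$ this ball lies in $U$, so $d(x)\ge t$. Since $\{d=t\}$ is null, $U_t^*\subset U_t$ a.e.
\end{proof}

We split each level set of $d$ into its parts inside and outside $\Omega$, and we record how much of $\partial\Omega$ lies at depth at most $t$:
\begin{gather*}
a(t)=\Hm(\{d=t\}\cap\Omega),\qquad b(t)=\Hm(\{d=t\}\setminus\Omega),\\
m(t)=\Hm(\partial\Omega\cap\{d\le t\}).
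\end{gather*}

\begin{theorem}\label{thm:parallel}
We have $d\le R_*$, and $P(U_t)\le\omega(R_*-t)_+^{n-1}$ for all $t>0$. Moreover, for a.e.\ $t>0$,
\begin{align}
a(t)+b(t)&\le\omega\,(R_*-t)_+^{n-1},\label{eq:ab}\\
m(t)+b(t)&\ge\Ph(\Omega).\label{eq:mb}
\end{align}
\end{theorem}

\begin{proof}
Suppose that $U_t\ne\emptyset$. Then $U_t+B_t\subset U\subset\Omega^*$ a.e., so $R_*(U_t+B_t)\le R_*$. Lemma~\ref{lem:hull}(iv) gives $R_*(B_t)=t$. By Theorem~\ref{thm:BMhull},
\[
R_*(U_t)+t\le R_*.
\]
This implies $d\le R_*$ and, by Lemma~\ref{lem:ownhull}, the bound for $P(U_t)$. Inequality \eqref{eq:ab} follows from \ref{P4}.

The open set $\Omega\cup U_t$ is a competitor for $\Ph(\Omega)$, and
\[
\partial(\Omega\cup U_t)\subset(\partial\Omega\setminus U_t)\cup(\partial U_t\setminus\Omega)\subset\big(\partial\Omega\cap\{d\le t\}\big)\cup\big(\{d=t\}\setminus\Omega\big).
\]
So \eqref{eq:mb} follows from \ref{P3}.
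\end{proof}

The quantity $b$ enters the two inequalities in opposite roles. Whatever is missing from $m$ in \eqref{eq:mb} is also missing from $a$ in \eqref{eq:ab}.

\section{Application to the Robin problem}\label{sec:robin}

From now on $\Omega$ is a bounded Lipschitz open set, $1<p<\infty$ and $\alpha>0$. Put $\beta=\alpha^{1/(p-1)}$, so that $\beta^p=\alpha\beta$. For $\Lambda>0$ define
\[
J_\Omega(u)=\int_\Omega\big(|\nabla u|^p+\Lambda|u|^p\big)\,dx-\alpha\int_{\partial\Omega}|u|^p\,d\Hm,\qquad\gamma=\Lambda-(p-1)\alpha\beta .
\]
By \eqref{eq:lambda}, every $u\neq0$ gives the bound
\begin{equation}\label{eq:test}
\lambda(\Omega)\le-\Lambda+\frac{J_\Omega(u)}{\int_\Omega|u|^p\,dx}.
\end{equation}
We identify a function $\psi$ on $[0,R]$ with the radial function $\psi(|x|)$ on $B_R$.

\subsection{Transplantation from the ball}

\begin{proposition}\label{prop:transplant}
Assume that $\gamma\ge0$. Let $R\ge R_*(\Omega)$ and $\vartheta=\Ph(\Omega)/P(B_R)\le1$. Let $\psi\in C^1[0,R]$ be positive and nondecreasing, and put $u=\psi(R-d)$ with $d$ as in \eqref{eq:d}. Then $\int_\Omega u^p\le\int_{B_R}\psi^p$, and
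\begin{equation}\label{eq:transplant}
J_\Omega(u)\le\vartheta\,J_{B_R}(\psi)-\psi(0)^p\Big[\gamma\big(\vartheta|B_R|-|\Omega|\big)+\alpha\big(P(\Omega)-\Ph(\Omega)\big)\Big].
\end{equation}
\end{proposition}

\begin{proof}
The function $u$ is well defined and Lipschitz, because $0\le d\le R_*\le R$. For $0\le t\le R$ put
\[
f(t)=\psi(R-t),\quad s(t)=\omega(R-t)^{n-1},\quad e=|f'|^p+\Lambda f^p,\quad g=-(f^p)'\ge0 .
\]
All integrals in $t$ are over $(0,R)$.

\emph{Step 1: two pointwise bounds.} Since $(R_*-t)_+\le(R_*/R)(R-t)$, inequality \eqref{eq:ab} gives
\begin{equation}\label{eq:abs}
a+b\le\vartheta s\qquad\text{a.e.}
\end{equation}
By Young's inequality, $\alpha g=p\,\alpha f^{p-1}|f'|\le|f'|^p+(p-1)\alpha\beta f^p$. Hence
\begin{equation}\label{eq:young}
e\ \ge\ e-\alpha g\ \ge\ \gamma f^p\ \ge\ \gamma\,\psi(0)^p .
\end{equation}

\emph{Step 2: the volume terms.} As $|\nabla d|=1$ a.e.\ in $\Omega$, \ref{P4} gives
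\[
|\Omega|=\int a\,dt,\qquad\int_\Omega u^p=\int f^pa\,dt,\qquad\int_\Omega\big(|\nabla u|^p+\Lambda u^p\big)=\int e\,a\,dt .
\]
The second identity and \eqref{eq:abs} prove that $\int_\Omega u^p\le\int f^ps\,dt=\int_{B_R}\psi^p$.

\emph{Step 3: the boundary term.} On $\partial\Omega$ we have $u(x)^p=\psi(0)^p+\int_{d(x)}^Rg\,dt$. By Fubini's theorem and \eqref{eq:mb},
\begin{align*}
\int_{\partial\Omega}u^p\,d\Hm&=\psi(0)^pP(\Omega)+\int g\,m\,dt\\
&\ge\psi(0)^p\big(P(\Omega)-\Ph(\Omega)\big)+\psi(R)^p\,\Ph(\Omega)-\int g\,b\,dt .
\end{align*}

\emph{Step 4: conclusion.} On the ball, $\vartheta J_{B_R}(\psi)=\vartheta\int e\,s\,dt-\alpha\psi(R)^p\Ph(\Omega)$. Combining this with Steps~2 and~3,
\begin{align*}
J_\Omega(u)-\vartheta J_{B_R}(\psi)\le{}&-\int e\,(\vartheta s-a-b)\,dt-\int(e-\alpha g)\,b\,dt\\
&-\alpha\,\psi(0)^p\big(P(\Omega)-\Ph(\Omega)\big).
\end{align*}
By \eqref{eq:abs} and \eqref{eq:young}, the sum of the two integrals is at least
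\[
\gamma\,\psi(0)^p\int(\vartheta s-a)\,dt=\gamma\,\psi(0)^p\big(\vartheta|B_R|-|\Omega|\big).\qedhere
\]
\end{proof}

The facts about the ball that we need are standard; we prove them for completeness.

\begin{lemma}\label{lem:ball}
Let $R>0$ and $\Lambda=-\lambda(B_R)$. The infimum \eqref{eq:lambda} for $B_R$ is attained by a positive radial function $\psi\in C^1[0,R]$, and
\begin{gather}
0\le\psi'\le\beta\psi\ \text{ on }[0,R],\qquad\psi'(R)=\beta\psi(R),\label{eq:psi}\\
\frac{(n-1)\alpha}{R}\le\gamma\le\frac{n\alpha}{R}.\label{eq:gamma}
\end{gather}
\end{lemma}

\begin{proof}
Constant test functions show that $\Lambda>0$. A minimizer $u$ exists, by the compactness of the trace and the inequality $\int_{\partial B_R}|u|^p\le\varepsilon\int_{B_R}|\nabla u|^p+C_\varepsilon\int_{B_R}|u|^p$. Let $\psi(\rho)^p$ be the mean of $|u|^p$ over $\partial B_\rho$. By H\"older's inequality, passing from $u$ to $\psi$ does not increase the gradient term, and it preserves the other two terms. So $\psi\ge0$ is a minimizer. Radial variations give
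\begin{equation}\label{eq:ode}
\rho^{n-1}|\psi'|^{p-2}\psi'(\rho)=\Lambda\int_0^\rho\psi(\sigma)^{p-1}\sigma^{n-1}\,d\sigma,\qquad\psi'(R)^{p-1}=\alpha\,\psi(R)^{p-1}.
\end{equation}
Thus $\psi$ is nondecreasing, hence bounded, hence of class $C^1$ on $[0,R]$. Also $(\psi')^{p-1}\le\Lambda\rho\,\psi^{p-1}/n$. By Gronwall's inequality $\psi(0)>0$, since otherwise $\psi\equiv0$.

Put $z=(\psi'/\psi)^{p-1}$. Then $z(0)=0$ and $z(R)=\alpha$. On $(0,R]$ the function $z$ is positive and smooth, and by \eqref{eq:ode}
\begin{equation}\label{eq:riccati}
z'+\frac{n-1}{\rho}\,z+(p-1)\,z^{\frac p{p-1}}=\Lambda .
\end{equation}
Differentiating, we see that $z''=(n-1)z/\rho^2>0$ wherever $z'=0$. So $z$ has no interior maximum. Hence $z\le\alpha$, which is \eqref{eq:psi}, and $z'(R)\ge0$. Evaluating \eqref{eq:riccati} at $R$ gives $\gamma=z'(R)+(n-1)\alpha/R$, which is the lower bound in \eqref{eq:gamma}. Finally, \eqref{eq:riccati} and $z\le\alpha$ give $(\rho^{n-1}z)'\ge\gamma\rho^{n-1}$. Integrating over $(0,R)$ yields the upper bound.
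\end{proof}

\subsection{Prescribed surface area}

\begin{theorem}\label{thm:perimeter}
Let $R\ge R_*(\Omega)$. Let $\psi$ and $\gamma$ be as in Lemma~\ref{lem:ball}, and put $c=\gamma\,\psi(0)^p/\int_{B_R}\psi^p>0$. Then
\begin{equation}\label{eq:perimeter}
\lambda(\Omega)\ \le\ \lambda(B_R)-c\,\Big(\frac Rn\,P(\Omega)-|\Omega|\Big).
\end{equation}
The expression in parentheses is nonnegative, and it vanishes only if $\Omega$ is a ball of radius $R$. If $P(B_R)=P(\Omega)$, it equals $|B_R|-|\Omega|$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:hull}(iv),
\[
\frac Rn\,P(\Omega)\ \ge\ \frac{R_*}{n}\,\Ph(\Omega)=|B_{R_*}|\ \ge\ |\Omega| .
\]
Equality throughout forces $R=R_*$ and makes $\Omega$ a ball of this radius up to a null set. A Lipschitz open set is the interior of its closure, so $\Omega$ is then a ball.

Apply Proposition~\ref{prop:transplant} with $\Lambda=-\lambda(B_R)$; here $\gamma>0$ by \eqref{eq:gamma}. We have $J_{B_R}(\psi)=0$ and $\vartheta|B_R|=R\,\Ph(\Omega)/n$. Also $\alpha\ge\gamma R/n$ by \eqref{eq:gamma}, and $P(\Omega)\ge\Ph(\Omega)$. So \eqref{eq:transplant} gives
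\[
J_\Omega(u)\le-\gamma\,\psi(0)^p\Big(\frac Rn\,P(\Omega)-|\Omega|\Big)\le0 .
\]
Since $\int_\Omega u^p\le\int_{B_R}\psi^p$, inequality \eqref{eq:perimeter} follows from \eqref{eq:test}.
\end{proof}

Theorem~C is a special case, because $P(\Omega)\ge\Ph(\Omega)$. We note two consequences. Let $\mathcal A(\Omega)$ be the Fraenkel asymmetry, that is, the minimum of $|\Omega\,\triangle\,D|/|\Omega|$ over the balls $D$ with $|D|=|\Omega|$.

\begin{corollary}\label{cor:stability}
If $P(B_R)=P(\Omega)$, then $\lambda(B_R)-\lambda(\Omega)\ge c'\mathcal A(\Omega)^2$, where $c'>0$ depends only on $n,p,\alpha,R$.
\end{corollary}

\begin{proof}
By Fusco, Maggi and Pratelli \cite{FMP08}, $P(\Omega)\ge P(D)(1+c_n\mathcal A(\Omega)^2)$ for a ball $D$ with $|D|=|\Omega|$. Hence $|\Omega|\le|B_R|/(1+c_n\mathcal A(\Omega)^2)$. Now use \eqref{eq:mainC} and $\mathcal A\le2$.
\end{proof}

\begin{corollary}\label{cor:trace}
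Let $T(\Omega)$ be the largest constant such that
\[
T(\Omega)\int_{\partial\Omega}|u|^p\,d\Hm\le\int_\Omega\big(|\nabla u|^p+|u|^p\big)\,dx\qquad\text{for all }u\in W^{1,p}(\Omega).
\]
If $B$ is a ball with $P(B)=P(\Omega)$, then $T(\Omega)\le T(B)$, with equality only if $\Omega$ is a ball.
\end{corollary}

\begin{proof}
Take $\alpha=T(B)$. This constant is attained, so $\lambda(B)=-1$. If $\Omega$ is not a ball, then $\lambda(\Omega)<-1$ by Theorem~C. Hence some $u$ satisfies $\int_\Omega(|\nabla u|^p+|u|^p)<\alpha\int_{\partial\Omega}|u|^p$.
\end{proof}

\begin{remark}
Theorem~C links two classical inequalities. As $\alpha\to0$ we have $\lambda(\Omega)/\alpha\to-P(\Omega)/|\Omega|$ for connected $\Omega$, and the limit is the isoperimetric inequality. For $p=2$ and smooth $\Omega$, we have $\lambda(\Omega)=-\alpha^2-\alpha\max H+o(\alpha)$ as $\alpha\to\infty$ \cite{PP15}. The limit is then $\max H\ge(n-1)/R$ for $P(\Omega)=P(B_R)$, which is Almgren's comparison of area and mean curvature \cite{Almgren86} for boundaries.
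\end{remark}

\section{Prescribed volume}\label{sec:volume}

If the volume is fixed, the comparison ball of Theorem~\ref{thm:perimeter} is too large. For small $\alpha$, the volume term in \eqref{eq:transplant} makes up the difference.

\begin{theorem}\label{thm:volume}
Suppose that $|\Omega|=|B_r|$ and $\beta r\le(\log n)/(2p)$. If $\Omega$ is not a ball, then $\lambda(\Omega)<\lambda(B_r)$.
\end{theorem}

\begin{proof}
Let $\Lambda=-\lambda(B_r)$, and let $\psi$ and $\gamma$ be given by Lemma~\ref{lem:ball} for $B_r$. Put $R=R_*(\Omega)$ and $\kappa=R/r$. By Lemma~\ref{lem:hull}(iv), $\kappa>1$.

\emph{Step 1: reduction to small perimeter.} If $\alpha P(\Omega)>\Lambda|\Omega|$, a constant test function gives $\lambda(\Omega)<-\Lambda$, and we are done. Otherwise, using \eqref{eq:gamma} and $|\Omega|=rP(B_r)/n$,
\[
\kappa^{n-1}\le\frac{P(\Omega)}{P(B_r)}\le\frac{\Lambda r}{n\alpha}\le1+\frac{(p-1)\beta r}{n}\le1+\frac{\log n}{2n}.
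\]
Since $(\log n)/n\le1/e$, we obtain
\begin{equation}\label{eq:kappa}
\kappa<\frac65,\qquad\kappa-1\le\frac{\kappa^{n-1}-1}{n-1}<\frac1{5(n-1)} .
\end{equation}

\emph{Step 2: the test function.} Extend $\psi$ to $[r,R]$ by $\psi(\rho)=\psi(r)\exp(\beta(\rho-r))$. By \eqref{eq:psi}, the extension is of class $C^1$ and
\begin{equation}\label{eq:growth}
\psi(\rho)\le\psi(0)\exp(\beta R)\qquad\text{on }[0,R].
\end{equation}
On $[r,R]$ we have $(\psi')^p+\Lambda\psi^p=\gamma\psi^p+\alpha(\psi^p)'$. Since $J_{B_r}(\psi)=0$, an integration by parts gives
\[
J_{B_R}(\psi)=\int_r^R\psi^p\Big(\gamma-\frac{(n-1)\alpha}{\rho}\Big)\,\omega\rho^{n-1}\,d\rho .
\]
Apply Proposition~\ref{prop:transplant} with $\vartheta=1$, drop the last term of \eqref{eq:transplant}, and use $|B_R|-|\Omega|=\int_r^R\omega\rho^{n-1}d\rho$. We get
\begin{equation}\label{eq:Jvol}
J_\Omega(u)\le\int_r^R\psi^p\Big[\gamma\Big(1-\frac{\psi(0)^p}{\psi^p}\Big)-\frac{(n-1)\alpha}{\rho}\Big]\,\omega\rho^{n-1}\,d\rho .
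\end{equation}

\emph{Step 3: the sign.} By \eqref{eq:gamma} and \eqref{eq:growth}, the expression in square brackets is at most
\[
\frac{n\alpha}{r}\Big(1-\frac{n-1}{n\kappa}-\exp(-p\beta R)\Big).
\]
By \eqref{eq:kappa} we have $p\beta R=p\beta r\kappa\le\frac35\log n$, so $\exp(-p\beta R)\ge n^{-3/5}$. Also $1/\kappa\ge1-(\kappa-1)$, so \eqref{eq:kappa} gives
\[
1-\frac{n-1}{n\kappa}\le\frac1n+\frac{n-1}{n}(\kappa-1)<\frac6{5n}<n^{-3/5}.
\]
The last inequality holds because $n^{2/5}\ge2^{2/5}>6/5$. Hence the integrand in \eqref{eq:Jvol} is negative. Since $R>r$, we conclude that $J_\Omega(u)<0$, and $\lambda(\Omega)<-\Lambda$ by \eqref{eq:test}.
\end{proof}

\end{document}
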